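# Shamir's scheme is locally leakage resilient at every constant rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benhamouda, Degwekar, Ishai and Rabin conjectured that Shamir's secret sharing over a prime field tolerates one bit of leakage from every share whenever the threshold $t$ is a constant fraction of the number $n$ of parties. For arbitrary evaluation points this was known for $t\ge 0.489n$. We prove it at every constant rate, for every prime $p>n$, all evaluation points, and any constant number of leaked bits. We also find the exact exponent: with one leaked bit per share, the worst-case statistical distance is $(2/\pi+o(1))^t$.

## 1. Introduction

In Shamir's scheme with threshold $t$, a secret $\sigma\in\mathbb F=\mathbb F_p$ is shared by choosing a uniformly random polynomial $f$ of degree less than $t$ with $f(0)=\sigma$. Party $i$ receives $f(x_i)$, where $x_1,\dots,x_n$ are distinct and nonzero. A *local leakage with $q$ outcomes* passes each share independently through its own channel $Q_i$ from $\mathbb F$ to a set of size $q$. Let $\mathcal L_\sigma$ be the joint law of the $n$ outputs.

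The conjecture of [BDIR] is that, for $q=2$ and every fixed $R>0$, the distance $d_{TV}(\mathcal L_\sigma,\mathcal L_{\sigma'})$ is negligible whenever $t\ge Rn$.

### Previous results

* **One bit, arbitrary evaluation points.** The required rate fell from about $0.9$ [BDIR] to $0.69$ [KK] and $0.668$ [Ka]. Sun and Wootters [SW] and Nguyen [N2] independently reached $1/2-\delta$ for a small $\delta>0$. Zhang, Wang and Kong [ZWK] reached $0.489$.
* **More bits.** Resilience to any constant number of bits was known at rates above $1/2$ [SW, N2]. In that range [N2] allows logarithmically many bits.
* **Generic cases.** Every constant rate was known for almost all one-bit leakage functions [N1]. Hwang, Maji, Shkredov and Ye [HMSY] obtained every constant rate for almost all evaluation points, when $\log p$ is polynomially large in $n$.

### New results

Put $\theta_q=\frac q\pi\sin\frac\pi q<1$, so that $\theta_2=2/\pi$.

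**Theorem 1.** *Fix $R\in(0,1)$, $q\ge2$ and $0<\varepsilon<\theta_q$. Let $n$ be sufficiently large, $p>n$ prime, and $Rn\le t\le n$. For all evaluation points, every local leakage with $q$ outcomes, and all secrets $\sigma,\sigma'$,*
$$d_{TV}(\mathcal L_\sigma,\mathcal L_{\sigma'})\le(\theta_q+\varepsilon)^t .$$
*Conversely, for all evaluation points, some deterministic leakage and some pair of secrets give distance at least $(\theta_q-\varepsilon)^t$.*

Let $V_k$ be the space of polynomials over $\mathbb F$ of degree less than $k$. In this paper a *code* is a generalized Reed–Solomon code
$$C=\{(w_if(x_i))_{i\le n}:f\in V_k\},$$
with distinct $x_i$, nonzero $w_i$ and $k\le n$. Its rate is $k/n$.

**Theorem 2.** *Fix $R,\alpha,\varepsilon\in(0,1)$ and let $n$ be sufficiently large. Let $X$ be uniform on a coset of a code of dimension $k\ge Rn$. If $S_i\subseteq\mathbb F$ and $|S_i|\ge\alpha p$ for all $i$, then*
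$$\left|\frac{\Pr[X\in S_1\times\dots\times S_n]}{\prod_i(|S_i|/p)}-1\right|\le\Big(\frac{\sin\pi\alpha}{\pi\alpha}+\varepsilon\Big)^k .$$

Thus every large instance of Optimal Polynomial Intersection over a prime field, with constant rate and density, has a perfect solution. This answers the existential question in [SW]. That paper obtains an exponentially small relative error when $R>1/2$, when $R+\alpha>1$, when $R,\alpha>1/2-\delta$, and for random evaluation points over large fields.

Both theorems follow from one inequality. For $g:\mathbb F\to\mathbb C^q$ and a fixed $s\ge1$, define
$$u(g)=\max_{\deg P\le s}\big\|\mathbb E_x\,g(x)e_p(-P(x))\big\|_1,\qquad e_p(x)=e^{2\pi ix/p}.$$

**Theorem 3.** *Fix integers $s,q\ge1$ and reals $R\in(\frac1{s+1},1)$ and $M,\varepsilon>0$. Let $n$ be sufficiently large and let $X$ be uniform on a coset of a code of rate at least $R$. If all components of $g_1,\dots,g_n:\mathbb F\to\mathbb C^q$ are bounded by $M$, then*
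$$\Big\|\mathbb E\bigotimes_{i=1}^n g_i(X_i)\Big\|_1\le\prod_{i=1}^n\big(u(g_i)+\varepsilon\big).\tag{1}$$

The results are asymptotic: $q$ is fixed, and we do not estimate how large $n$ must be.

### Method and credit

The starting point is the contraction argument of Amorino and Gloter for componentwise local privacy [AG]. They split each channel into an input-independent part and a perturbation, and expand over subsets of coordinates. When the low-order marginals of two laws agree, only the high-order terms survive, and the contraction factors multiply.

A leakage channel need not be private. But Theorem 3 shows that a code sees a channel only through its correlations with polynomial phases, and nonconstant phases are contracted by $\theta_q$. This gives Lemma 5. Related expansions appear in the leakage literature [KK, SW, N2], as do list recovery [MPSW, SW, N2] and Gowers norms [N1, SW, N2].

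The difficulty in Theorem 3 is that a function on $\mathbb F_p$ with large Gowers norm need not correlate with any polynomial phase. The main new step (Section 4) shows that the other obstructions cannot contribute on a Reed–Solomon code: their sumsets would grow and violate list recovery. Section 5 counts the polynomial phases that can contribute. Section 6 combines these facts.

## 2. Tools

Always $p\ge n$. Constants, $o(\cdot)$ terms and the meaning of "large $n$" depend only on parameters declared fixed. They never depend on $p$, the code or the functions.

Any $k$ coordinates of a uniform word in a code of dimension $k$ are independent and uniform. The dual is a code of dimension $n-k$. For $|T|\le k$, let $C[T]$ be the subcode vanishing on $T$. On the other coordinates it is a code of dimension $k-|T|$.

**List recovery.** Our one recent input is Jeronimo's theorem [J, Theorem 1.1], which builds on [BCPZZ]. Fix $\gamma\in(0,1)$ and $\ell$. Let $n$ be large, $p\ge n$ prime, $1\le k\le(1-\gamma)n$, and $|S_i|\le\ell$. Then at most $n^{O_{\gamma,\ell}(1)}$ polynomials $f\in V_k$ satisfy $f(x_i)\in S_i$ for at least $k+\lceil\gamma n\rceil$ indices. Taking $\gamma=R/3$ gives:

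> **(LR)** For fixed $R,\ell$ and lists $|S_i|\le\ell$, at most $n^{O(1)}$ polynomials of degree less than $(1-R)n$ satisfy $f(x_i)\in S_i$ for all but at most $Rn/2$ indices.

**Additive combinatorics.** We use three classical facts about nonempty finite subsets of abelian groups [TV]. Here $mA$ is the $m$-fold sumset.

* *Balog–Szemerédi–Gowers.* If $A$ has at least $c|A|^3$ solutions of $a_1+a_2=a_3+a_4$, then some $A'\subseteq A$ has $|A'|\ge c'|A|$ and $|A'+A'|\le|A'|/c'$, where $c'=c'(c)>0$.
* *Plünnecke.* If $|A+A|\le J|A|$, then $|mA|\le J^m|A|$.
* *Kneser.* If $S_1+\dots+S_m$ has trivial stabilizer, its size is at least $\sum_j|S_j|-m+1$.

**Box norms.** For a function $f(y_1,\dots,y_d)$ on a finite product, put
$$\|f\|_\square^{2^d}=\mathbb E_{y^0,y^1}\prod_{\omega\in\{0,1\}^d}\mathcal C^{d-|\omega|}f(y_1^{\omega_1},\dots,y_d^{\omega_d}),$$
where $\mathcal C$ is complex conjugation. A *cylinder product* is a product $c_1\cdots c_d$ in which $|c_j|\le1$ and $c_j$ does not depend on $y_j$. Let $\|f\|_{\rm cut}$ be the supremum of $|\mathbb E f\phi|$ over cylinder products $\phi$. For $|f|\le1$,
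$$\|f\|_\square^{2^d}\le\|f\|_{\rm cut}\le\|f\|_\square.\tag{2}$$
The first inequality follows by fixing $y^0$, and the second is the Gowers–Cauchy–Schwarz inequality. Box norms are multiplicative under tensor products.

The Gowers norm $\|f\|_{U^d(G)}$ is the box norm of $f(y_1+\dots+y_d)$ on $G^d$. It is nondecreasing in $d$, and $\|f\|_{U^1}=|\mathbb Ef|$. If $P$ has degree $j$ with $1\le j\le s<p$, then $\|e_p(P)\|_{U^j(\mathbb F)}^{2^j}=\mathbb E\,e_p(h_1\cdots h_j)\le s/p$. Hence
$$\|e_p(P)\|_{U^d(\mathbb F)}=o(1)\qquad\text{if }1\le d\le\deg P\le s.\tag{3}$$

**Kernels.** A *kernel* on a product $G_1\times\dots\times G_d$ of finite abelian groups is a function $\rho$ with $|\rho|\le1$ that has nonnegative Fourier coefficients in each variable whenever the others are fixed. These coefficients sum to at most $1$. Tensor products of kernels are kernels.

Averaging one variable over a subgroup sums the coefficients on its annihilator. Changing one variable at a time, we get for subgroups $H_j'\le H_j\le G_j$
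$$0\le\mathbb E_{H_1\times\dots\times H_d}\,\rho\le\mathbb E_{H_1'\times\dots\times H_d'}\,\rho.\tag{4}$$

If $|f|\le1$, then
$$\rho_f(h)=\mathbb E_y\prod_{\omega}\mathcal C^{d-|\omega|}f(y_1+\omega_1h_1,\dots,y_d+\omega_dh_d)$$
is a kernel, since in each variable it is an average of autocorrelations. Its mean is $\|f\|_\square^{2^d}$.

## 3. Theorem 3 implies Theorems 1 and 2

**Lemma 4.** *If $f:\mathbb F\to[0,1]$ has mean $\alpha$ and $1\le\deg P\le s$, then $|\mathbb E fe_p(-P)|\le\frac{\sin\pi\alpha}{\pi}+o(1)$.*

*Proof.* The left side equals $\mathbb Ef\psi$, where $\psi=\operatorname{Re}(\omega e_p(-P))$ for some $|\omega|=1$. With $c=\cos\pi\alpha$ we have $f\psi\le cf+(\psi-c)_+$. By (3) for the fixed nonzero multiples of $P$, and Weyl's criterion, $\omega e_p(-P(x))$ becomes equidistributed on the circle, uniformly in $P$ and $\omega$. So $\mathbb E(\psi-c)_+=\frac{\sin\pi\alpha}\pi-c\alpha+o(1)$. ∎

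**Lemma 5 (componentwise contraction).** *Fix $0<\theta<\theta'<1$. In the setting of Theorem 3, let the code have dimension $k$ and put $m_i=\mathbb Eg_i$. Suppose $\|m_i\|_1\le1$, and $\|\mathbb Eg_ie_p(-P)\|_1\le\theta+o(1)$ whenever $1\le\deg P\le s$. Then for large $n$,*
$$\Big\|\mathbb E\bigotimes_i g_i(X_i)-\bigotimes_i m_i\Big\|_1\le(\theta')^k .$$

*Proof.* Consider the vector-valued polynomial
$$F(z)=\mathbb E\bigotimes_i\big(m_i+z(g_i(X_i)-m_i)\big).$$
Expand over subsets of coordinates. Since $X$ is $k$-wise uniform, the coefficients of $z,\dots,z^k$ vanish.

Fix $\lambda\in(1/\theta',1/\theta)$. On $|z|=\lambda$ the factors are uniformly bounded, and by (3) each has $u\le1$ for large $n$. Theorem 3 gives $\|F(z)\|_1\le e^{o(n)}$ there. By Cauchy's estimate,
$$\|F(1)-F(0)\|_1\le e^{o(n)}\sum_{j>k}\lambda^{-j}\le(\theta')^k.\qquad∎$$

*Proof of Theorem 2.* Choose $s>1/R$. Apply Lemmas 4 and 5 to $g_i=(p/|S_i|)1_{S_i}$, using that $\sin(\pi x)/(\pi x)$ decreases on $(0,1]$. ∎

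*Proof of Theorem 1.* Choose $s>2/R$. The shares are $(\sigma+x_if(x_i))_i$ with $f\in V_{t-1}$ uniform. So they are uniform on a coset of a code of dimension $t-1$.

Let $g_i(x)$ be the probability vector $Q_i(\cdot\mid x)$. Lemma 4 and concavity of the sine give the hypothesis of Lemma 5 with $\theta=\theta_q$. Hence each $\mathcal L_\sigma$ is within $(\theta_q+o(1))^{t-1}$ of the same product law. This proves the upper bound.

For the converse, Lagrange interpolation gives nonzero $c_i$ such that the values $y_i=c_iX_i$, $i\le t$, are uniform subject to $\sum_i y_i=\sigma$. View $y_i$ in $\{0,\dots,p-1\}$ and leak $\lfloor qy_i/p\rfloor$. Put
$$\phi(y)=e^{2\pi i\lfloor qy/p\rfloor/q},\qquad G(\sigma)=\mathbb E\Big[\prod_{i\le t}\phi(y_i)\,\Big|\,\sigma\Big].$$
Then $\mathbb E_\sigma(G(\sigma)-G(0))e_p(-\sigma)=\hat\phi(1)^t$, and a Riemann sum gives $|\hat\phi(1)|=\theta_q+o(1)$. Finally, $2d_{TV}(\mathcal L_\sigma,\mathcal L_0)\ge|G(\sigma)-G(0)|$. ∎

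## 4. Rigidity of kernels

We first show that dense subsets of a product of sets far from lines have rapidly growing sumsets.

**Lemma 6.** *Let $M\ge1$ be an integer, $m=2M$ and $N\ge2M$. Let $A_1,\dots,A_b\subseteq\mathbb F^2$ each have at most $N$ points, with at most $p/M$ on any line. For nonempty $Z_1,\dots,Z_m\subseteq\prod_iA_i$,*
$$|Z_1+\dots+Z_m|\ge(MN/27)^b\prod_j(|Z_j|/N^b)^{3/m}.$$

*Proof.* First take nonempty $S_1,\dots,S_m\subseteq A_1$. Let $S$ be their sumset and $\gamma\le1$ the geometric mean of the numbers $|S_j|/N$. We claim
$$|S|\ge MN\gamma^2.\tag{5}$$

* If $\gamma\le1/M$, use $|S|\ge\max_j|S_j|\ge\gamma N$.
* If $S$ has nontrivial stabilizer, it is a union of parallel lines. Each $S_j$ meets at least $M|S_j|/p$ lines in that direction, so $|S|\ge M\gamma N$.
* Otherwise $\gamma N\ge2$, and Kneser's theorem gives $|S|\ge m(\gamma N-1)\ge M\gamma N$.

Now induct on $b$, the case $b=0$ being trivial. Let $N^{b-1}f_j(x)$ be the size of the fibre of $Z_j$ over $x\in A_1$, and put $\gamma_j=|Z_j|/N^b$. There is $\tau_j>0$ such that $S_j=\{f_j\ge\tau_j\}$ satisfies
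$$(|S_j|/N)^2\tau_j^3\ge\gamma_j^3/27.$$
Indeed, otherwise
$$\gamma_j=\int_0^\infty\frac{|\{f_j\ge\tau\}|}{N}\,d\tau<\int_0^\infty\min\{1,(\gamma_j/3\tau)^{3/2}\}\,d\tau=\gamma_j .$$
By induction, the fibre of $\sum_jZ_j$ over each point of $\sum_jS_j$ has size at least $(MN/27)^{b-1}\prod_j\tau_j^{3/m}$. Multiply by (5). ∎

**Lemma 7.** *Fix $R,\varepsilon\in(0,1)$ and $K>0$. There are $\eta,K'>0$ such that the following holds for large $n$. Let $C_1,C_2$ be codes of rate at least $R$, and let $\rho_i$ be kernels on $\mathbb F\times\mathbb F$ with*
$$\mathbb E_{y\in C_1,z\in C_2}\prod_i\rho_i(y_i,z_i)\ge e^{-Kn}.$$
*Then there are a set $T$ with $|T|\le\varepsilon n$ and elements $a_i\in\mathbb F$, $i\notin T$, such that*

1. $\mathbb E_{y,z\in\mathbb F}\,\rho_i(y,z)e_p(-a_iyz)\ge\eta$ *for all $i\notin T$;*
2. $\mathbb E_{y\in C_1,z\in C_2[T]}\,e_p\big(\sum_{i\notin T}a_iy_iz_i\big)\ge e^{-K'n}$.

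*Proof.* We may assume $\varepsilon\le R/2$. Put $b=\lfloor\varepsilon n/3\rfloor$, $D=C_2^\perp$, and
$$\mu_i(y,\xi)=\mathbb E_z\,\rho_i(y,z)e_p(-\xi z).$$
Then $\mu_i\ge0$ and $\sum_\xi\mu_i(y,\xi)\le1$. The hypothesis becomes
$$\mathbb E_{y\in C_1}\sum_{\xi\in D}\prod_i\mu_i(y_i,\xi_i)\ge e^{-Kn}.\tag{6}$$
Expanding $\rho_i(y,z)$ in the variable $y$ writes $\mu_i$ in terms of the characters of $\mathbb F^2$:
$$\mu_i=\sum_\chi c_\chi\chi,\qquad0\le c_\chi\le1/p,\qquad\sum_\chi c_\chi\le1.\tag{7}$$
Fix $\delta>0$ so small that $2^{n+1}\delta^b\le\frac12e^{-Kn}$ for large $n$.

*Step 1: pieces of small doubling.* The set $\{\mu_i\ge\delta\}$ has at most $1/\delta$ points on each vertical line. So it has at most $N:=p/\delta$ points. If $A$ is a subset with $E(A)$ additive quadruples, then (7) and Hölder's inequality give
$$(\delta|A|)^4\le\sum_\chi c_\chi\Big|\sum_{a\in A}\chi(a)\Big|^4\le pE(A).$$
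Thus $E(A)\ge\delta^5|A|^3$ whenever $|A|\ge\delta p$.

Apply Balog–Szemerédi–Gowers repeatedly. This partitions $\{\mu_i\ge\delta\}$ into a remainder of size less than $\delta p$ and at most $J$ *pieces* $A$ with $|A+A|\le J|A|$. Here $J=J(\delta)$.

*Step 2: choosing pieces.* Let $B$ be a set of $b$ coordinates. A word of $D$ is determined by its coordinates outside $B$. So the terms of (6) with $\mu_i(y_i,\xi_i)<\delta$ for all $i\in B$ contribute at most $\delta^b$. Since $y_B$ is uniform, the terms with $(y_i,\xi_i)$ in the remainder for all $i\in B$ also contribute at most $\delta^b$.

Discard both kinds of terms for every $B$. At least $\frac12e^{-Kn}$ remains. By pigeonhole there are a set $T_0$ with $|T_0|\le2b$ and pieces $A_i$, $i\notin T_0$, such that the terms with $(y_i,\xi_i)\in A_i$ for all $i\notin T_0$ contribute at least $e^{-K_1n}$. Here $K_1$ depends only on $K$ and $J$.

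For each $y$ the inner sum in (6) is at most $1$. Hence there is a set $Z\subseteq C_1\times D$ of such pairs, with distinct $y$'s, satisfying
$$|Z|\ge e^{-K_1n}|C_1|.$$

*Step 3: most pieces have many points on a line.* Fix an integer $M$ with $(M\delta^3/27)^be^{-4K_1n}\ge2^n$ for large $n$, and put $m=2M$.

The piece $A_i$ meets at least $\delta|A_i|$ vertical lines, and $|(m+2)A_i|\le J^{m+2}|A_i|$. So every vertical fibre of $(m+1)A_i$ has at most $J^{m+2}/\delta$ points. Applying (LR) to $D$, separately for each $y\in C_1$, gives
$$|(m+1)Z|\le n^{O(1)}|C_1|.\tag{8}$$

Suppose that for a set $B$ of $b$ indices outside $T_0$, each $A_i$ has at most $p/M$ points on every line. The projection $Z_B$ has at least $e^{-K_1n}p^b$ points, because $y_B$ is uniform for $y\in C_1$. Some fibre of $Z\to Z_B$ has at least $|Z|/N^b$ points. Add this fibre to one lift in $mZ$ of each point of $mZ_B$. Lemma 6 gives
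$$|(m+1)Z|\ge\frac{|Z|}{N^b}\,|mZ_B|\ge\Big(\frac{M\delta^3}{27}\Big)^be^{-4K_1n}|C_1|\ge2^n|C_1|.$$
This contradicts (8).

So there is $T\supseteq T_0$ with $|T|\le3b$ such that each $A_i$, $i\notin T$, has more than $p/M$ points on some line. For large $n$ this line is not vertical. Let $a_i$ be its slope.

*Step 4: conclusion.* By (7), the sum of $\mu_i$ over a line is at most its sum over the parallel line through the origin. Thus $\mathbb E_y\,\mu_i(y,a_iy)\ge\delta/M$, which is assertion 1.

The piece $A_i$ meets at most $|A_i+A_i|/(p/M)\le JM/\delta$ lines of slope $a_i$. So $(\xi_i-a_iy_i)_{i\notin T}$ is constant on a subset of $Z$ of size at least $e^{-K'n}|C_1|$. Subtract one element of this subset from all its elements. We obtain at least $e^{-K'n}|C_1|$ words $y\in C_1$ for which $(a_iy_i)_{i\notin T}$ extends to a word of $D$. For these $y$ the average over $z$ in assertion 2 equals $1$. For all other $y$ it is nonnegative. ∎

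For a kernel on $\mathbb F^d$, define
$$[\rho]=\max_{a\in\mathbb F}\big|\mathbb E_h\,\rho(h)e_p(-ah_1\cdots h_d)\big|.$$

**Proposition 8.** *Fix $d\ge1$, $R,\varepsilon\in(0,1)$ and $K>0$. There is $\eta>0$ such that the following holds for large $n$. If $C_1,\dots,C_d$ are codes of rate at least $R$ and $\rho_i$ are kernels on $\mathbb F^d$ with*
$$\mathbb E_{h_1\in C_1,\dots,h_d\in C_d}\prod_i\rho_i(h_{1,i},\dots,h_{d,i})\ge e^{-Kn},$$
*then $[\rho_i]\ge\eta$ for all but at most $\varepsilon n$ indices.*

*Proof.* We may assume $\varepsilon\le R/8$. If $d=1$, the average is $\sum_{\xi\in C_1^\perp}\prod_i\hat\rho_i(\xi_i)$. As in Step 2 above, this is at most $\prod_{i\in B}[\rho_i]$ for any set $B$ of size $\lceil\varepsilon n\rceil$. So $\eta=e^{-K/\varepsilon}$ works.

Let $d\ge2$. Write the variables as $(y,z,w)$, with $w$ a $(d-2)$-tuple, and define a kernel on $\mathbb F^{d-1}$ by
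$$\rho_i'(z,w)=\mathbb E_{y\ne0}\,\rho_i(y,z/y,w).$$
Let $\nu_i(a;w)\ge0$ be its Fourier coefficients in $z$. Each differs by at most $2/p$ from $\mathbb E_{y,z}\,\rho_i(y,z,w)e_p(-ayz)$. In particular $[\rho_i]\ge[\rho_i']-2/p$.

For at least a fraction $\frac12e^{-Kn}$ of $w\in C_3\times\dots\times C_d$, the average over $C_1\times C_2$ is at least $\frac12e^{-Kn}$. Apply Lemma 7 to each such $w$. One set $T$ serves for at least a fraction $2^{-n}$ of them. For every $w$,
$$\mathbb E_{y\in C_1,z\in C_2[T]}\prod_{i\notin T}\rho_i'(y_iz_i,w_i)=\sum_{(a_i)}\ \prod_{i\notin T}\nu_i(a_i;w_i)\cdot\mathbb E_{y\in C_1,z\in C_2[T]}\,e_p\Big(\sum_{i\notin T}a_iy_iz_i\Big),$$
and all terms on the right are nonnegative. Keeping the terms supplied by Lemma 7 shows that the average over $w$ is at least $e^{-O(n)}$.

A uniform $y\in C_1$ has at least $\varepsilon n$ zeros with probability at most $2^np^{-\varepsilon n}=e^{-\omega(n)}$. So we may fix $y$ with fewer than $\varepsilon n$ zeros for which the average over $(z,w)$ is at least $e^{-O(n)}$. Let $T'$ be the union of $T$ and these zeros.

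By (4), restricting all remaining variables to the subcodes $C_j[T']$ does not decrease the average. The factors indexed by $T'\setminus T$ are then constants in $[0,1]$, and we drop them. Outside $T'$, the vectors $(y_iz_i)_i$ form a code. All $d-1$ codes now have rate at least $R/2$ and length at least $n/2$.

Induction bounds $[\rho_i']$, and hence $[\rho_i]$, from below outside at most $3\varepsilon n$ indices. Since $\varepsilon$ was arbitrary, we are done. ∎

## 5. Polynomial phases on a code

The next lemma is a polynomial form of Davenport's shrinking lemma.

**Lemma 9.** *Let $\lambda$ be a linear functional on $\mathbb F[x]$, and let $\operatorname{rk}(a,b)$ be the rank of $(f,g)\mapsto\lambda(fg)$ on $V_a\times V_b$. If $1\le c\le a\le b$, then $\operatorname{rk}(c,a+b-2c)\le\operatorname{rk}(a,b)$.*

*Proof.* Put $r=\operatorname{rk}(a,b)$. We may assume $r<c$. Some nonzero $v$ of degree $l\le r$ satisfies $\lambda(vV_b)=0$. Let $N\ge b$ be least with $\lambda(vx^N)\ne0$, allowing $N=\infty$.

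If $N<a+b-1-l$, consider the matrix $\lambda(vx^i\cdot x^{N-j})$ with $N-b<i,j<a-l$. It is triangular with nonzero diagonal, so its size $a+b-1-l-N$ is at most $r$. In all cases, therefore, $N\ge a+b-1-l-r$. It follows that $vV_{c-l}$ annihilates $V_{a+b-2c}$. The new rank is thus at most $l\le r$. ∎

Identify a code $C$ with $V_k$. Given polynomials $P_i(x)=\sum_{j\le s}a_{j,i}x^j$, the phase $\Phi(X)=\sum_iP_i(X_i)$ becomes
$$\Phi(f)=\text{const}+\sum_{j=1}^s\lambda_j(f^j),\qquad\lambda_j(g)=\sum_ia_{j,i}w_i^jg(x_i).$$

**Lemma 10.** *Fix $s,R,K$ and $0\le d\le s$. Suppose $k\ge Rn$, $n$ is large, and $\|e_p(\Phi)\|_{U^{d+1}(C)}\ge e^{-Kn}$. Then there are an integer $r=O(1+n/\log p)=o(n)$ and a nonzero polynomial $v$ of degree at most $r$ with*
$$\lambda_j(vV_{jk-r})=0\qquad(d<j\le s).$$
*Consequently $\sum_{j>d}\lambda_j(f^j)$ is constant on each coset of $W=vV_{k-r}$ in $V_k$.*

*Proof.* The consequence holds because $(f+g)^j-f^j\in vV_{jk-r}$ for $f\in V_k$ and $g\in W$.

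We use downward induction on $d$. For $d=s$ take $v=1$ and $r=0$. Now let $j=d+1\le s$. Since Gowers norms increase, induction supplies $v,r,W$ for the degrees above $j$.

Apply (4) to the kernel of $e_p(\Phi(y_1+\dots+y_j))$ and the subgroup $W$. Differencing $j$ times along $W$ removes all terms of $\Phi$ except the one of degree $j$. So, with $k'=k-r$ and $c=\lceil2^jKn/\log p\rceil+1$,
$$\mathbb E_{h_1,\dots,h_j\in V_{k'}}\,e_p\big(j!\,\lambda_j(v^jh_1\cdots h_j)\big)\ge e^{-2^jKn}\ge p^{1-c}.$$

The mean of $e_p$ of a bilinear form is $p^{-\text{rank}}$, and $k'\ge2c$ for large $n$. Apply Lemma 9 successively to the pairs $(h_1,h_j),\dots,(h_{j-1},h_j)$, fixing the other variables each time. The same lower bound then holds with $h_1,\dots,h_{j-1}\in V_c$ and $h_j\in V_b$, where $b=k'+(j-1)(k'-2c)$.

This new average is the probability that $\lambda_j(v^jh_1\cdots h_{j-1}V_b)=0$. The probability that one of $h_1,\dots,h_{j-1}$ is zero is at most $(j-1)p^{-c}<p^{1-c}$. So the event occurs for some nonzero $h_1,\dots,h_{j-1}$.

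Put $v'=v^jh_1\cdots h_{j-1}$ and $r'=r+j(r+2c)$. Then $jk-r'\le b$, which handles degree $j$. The higher degrees remain valid because $v\mid v'$ and $\deg v'\le r'-r$. ∎

**Lemma 11.** *Fix $s,R,K,\ell$, and let $C$ have rate at least $R$. Let each $\mathcal P_i$ consist of at most $\ell$ polynomials of degree at most $s$ with zero constant term. Then at most $e^{o(n)}$ tuples $(P_i)\in\prod_i\mathcal P_i$ satisfy*
$$\Big|\mathbb E_{X\in C}\,e_p\Big(\sum_iP_i(X_i)\Big)\Big|\ge e^{-Kn}.$$

*Proof.* It suffices to count the coefficient vectors $(a_{j,i})_i$ for each fixed $j$.

*Reduction to rational functions.* Use Lemma 10 with $d=0$ and one common value $r=O(1+n/\log p)$. The vector $(a_{j,i}w_i^jv(x_i))_i$ is orthogonal to the evaluations of $V_{k-r}$. By Reed–Solomon duality it equals $(w_i'h(x_i))_i$, where $w_i'=\prod_{l\ne i}(x_i-x_l)^{-1}$ and $\deg h<n-k+r\le(1-R/2)n$.

Let $S_i$ be the set of at most $\ell$ possible values of $a_{j,i}w_i^j/w_i'$. Let $\mathcal F$ be the set of rational functions $f$ such that:

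* the numerator has degree less than $(1-R/2)n$;
* the denominator has degree at most $r$;
* $f(x_i)\in S_i$ for all but at most $r$ indices, a pole counting as an exception.

Denominators are taken monic and in lowest terms. Then $h/v\in\mathcal F$. Each member of $\mathcal F$ accounts for at most $\binom nr\ell^r=e^{o(n)}$ coefficient vectors. So it suffices to show $|\mathcal F|\le e^{o(n)}$, and we may assume $\mathcal F\neq\emptyset$.

*Removing popular poles.* Put $\kappa=\log n$, so that $\kappa^r=e^{o(n)}$. As in proofs of the sunflower lemma, choose a monic $v_0$ of maximal degree that divides the denominators of at least $\kappa^{-\deg v_0}|\mathcal F|$ members. Multiply these members by $v_0$, and replace $S_i$ by $v_0(x_i)S_i$.

The resulting family $\mathcal F'$ satisfies the same three conditions, and $|\mathcal F|\le e^{o(n)}|\mathcal F'|$. By maximality, each irreducible polynomial divides the denominators of at most a fraction $1/\kappa$ of $\mathcal F'$.

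*Counting sums.* Fix $m$ and choose $f_1,\dots,f_m\in\mathcal F'$ independently and uniformly. Factor the denominator of $f_l$ as $v_lg_l$, where $g_l$ collects the full powers of those irreducibles that also divide another of the $m$ denominators. Then $\mathbb E\sum_l\deg g_l\le m^2r/\kappa$. So at least half of all tuples satisfy
$$\sum_l\deg g_l\le\Delta:=\lfloor2m^2r/\kappa\rfloor .$$
We have $p^\Delta=e^{o(n)}$. Indeed, if $\log p>n$ then $r=O(1)$ and $\Delta=0$, and otherwise $r\log p=O(n)$.

We count these tuples through their sum $F=\sum_lf_l$. Its numerator has degree less than $(1-R/2)n+mr$ and its denominator has degree at most $mr$. So $F$ is determined by its finite values at any $n-mr$ points. At $n-mr$ or more indices, $F(x_i)$ lies in the sumset $mS_i$, which has size at most $(m+1)^\ell$. Hence there are at most $(2(m+1)^\ell)^n$ possible sums.

Given $F$, write the partial fraction decomposition
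$$f_l=f_l^\circ+\alpha_l/v_l+\beta_l/g_l,$$
with $f_l^\circ$ a polynomial and the two fractions proper.

* The term $\alpha_l/v_l$ is the sum of the principal parts of $F$ at some of the irreducible factors of its denominator. There are at most $2^{mr}$ choices.
* There are at most $2p^{2\Delta}$ choices for $\beta_l/g_l$.
* Given these two terms, (LR) leaves $n^{O(1)}$ choices for $f_l^\circ$.

Therefore $|\mathcal F'|^m\le(2(m+1)^\ell)^ne^{o(n)}$. Since $m$ can be any constant, $|\mathcal F'|\le e^{o(n)}$. ∎

## 6. Proof of Theorem 3

Fix $s$ and $q$. A *class* $\mathcal G$ specifies, for every $p$, a translation-invariant set of functions $\mathbb F\to\mathbb C$ bounded by $1$. Call it *good* if, for every $R>1/(s+1)$ and $\varepsilon>0$, inequality (1) holds for large $n$ whenever all components of the $g_i$ lie in $\mathcal G$.

By translation invariance it suffices to check this on codes rather than cosets. By scaling, goodness gives (1) for components in $L\mathcal G$, for any fixed $L$. We must show that the class of all functions bounded by $1$ is good.

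### 6.1 Perturbation and approximation

**Lemma 12.** *Let $\mathcal G$ be a class. Suppose that for every $R>1/(s+1)$, every sufficiently small $\beta>0$ and every $\gamma\in(0,1)$, there are a good class $\mathcal G'$ and a constant $L$ with the following property. For large $n$, each $g\in\mathcal G$ has a splitting $g=g'+g''$ such that:*

*(a) $g'\in L\mathcal G'$, $|g''|\le3$ and $u(g'')\le\gamma$;*

*(b) for every code $C$ of rate at least $R$, all $g_i\in\mathcal G$ and all $T$ with $|T|\ge\beta n$,*
$$\Big|\mathbb E_{X\in C}\prod_{i\in T}g_i''(X_i)\prod_{i\notin T}g_i'(X_i)\Big|\le\gamma^n.$$

*Then $\mathcal G$ is good.*

*Proof.* Let $\varepsilon\le1$, $\gamma=\varepsilon/(4q)$ and $\Pi=\prod_i(u(g_i)+\varepsilon)$. Split every component of every $g_i$. Expand the tensor product according to the set $T$ of factors equal to $g_i''$.

By (b), the terms with $|T|\ge\beta n$ have total norm at most $(2q\gamma)^n\le2^{-n}\Pi$.

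If $|T|<\beta n$, condition on $X_T$. The other coordinates are uniform on a coset of a code of rate at least $R-\beta$, which exceeds $1/(s+1)$ for small $\beta$. We have $u(g_i')\le u(g_i)+\varepsilon/4$ and $u(g_i)\le q$. By goodness of $\mathcal G'$, this term has norm at most
$$(3q)^{|T|}\prod_{i\notin T}\Big(u(g_i)+\frac\varepsilon2\Big)\le\Big(\frac{6q}\varepsilon\Big)^{\beta n}\Big(1-\frac\varepsilon{4q}\Big)^n\Pi .$$
There are at most $(e/\beta)^{\beta n}$ such terms. If $\beta$ is small in terms of $R,q,\varepsilon$, their total is at most $\Pi/2$. ∎

We also need a standard bounded form of weak regularity; compare [TTV].

**Lemma 13.** *Let $\Psi$ be a family of functions on a finite set, each bounded by $1$. Suppose it is closed under products and conjugation and contains all constants of modulus at most $1$. For $\eta\in(0,1)$ there is $L=L(\eta)$ such that every $f$ with $|f|\le1$ splits as $f'+f''$ with*
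$$f'\in L\operatorname{conv}\Psi,\qquad|f'|\le2,\qquad\sup_{\psi\in\Psi}|\mathbb Ef''\psi|\le\eta.$$

*Proof.* Start with $f_0=0$. If some $\psi_{m+1}\in\Psi$ has $\operatorname{Re}\mathbb E(f-f_m)\overline{\psi_{m+1}}>\eta/2$, let $f_{m+1}$ be the pointwise projection of $f_m+\frac\eta2\psi_{m+1}$ onto the unit disc. Each step lowers $\mathbb E|f-f_m|^2$ by at least $\eta^2/4$. So the process stops at some $m\le4/\eta^2$, with all correlations of $f-f_m$ at most $\eta/2$.

Now $f_m=H(\psi_1,\dots,\psi_m)$ for a continuous function $H$ on the polydisc that depends only on $m$ and $\eta$. Approximate $H$ uniformly within $\eta/2$ by a polynomial in the variables and their conjugates. This defines $f'$. ∎

### 6.2 Atoms

For $0\le d\le s$, a *$d$-atom* is a function
$$g(x)=e_p(P(x))\;\mathbb E\big[b_0(y)b_1(y)\cdots b_d(y)\ \big|\ y_0+\dots+y_d=x\big],$$
where $y\in\mathbb F^{d+1}$ is uniform, $\deg P\le s$, $|b_j|\le1$, and $b_j$ does not depend on $y_j$. Without the phase, these are the generalized convolutions of [Z]. Call $b_0(y_1,\dots,y_d)$ the *leading factor*. Let $\mathcal A_d$ be the convex hull of the $d$-atoms. It is a class.

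For $d\ge1$, let $\Psi_d$ consist of the functions $e_p(ay_1\cdots y_d)\phi$, with $a\in\mathbb F$ and $\phi$ a cylinder product on $\mathbb F^d$. Put $\|b\|_*=\sup_{\psi\in\Psi_d}|\mathbb Eb\psi|$. We will use the following observation.

> **(★)** If $\deg P\le d$ and $a$ is the coefficient of $x^d$ in $P$, then every monomial of $P(y_0+\dots+y_d)-d!\,ay_1\cdots y_d$ omits one of $y_1,\dots,y_d$.

**Lemma 14.** *Fix $1\le d\le s$, $R,\varepsilon\in(0,1)$ and $K>0$. There is $\eta>0$ such that the following holds for large $n$. If $C$ has rate at least $R$ and $g_i$ are $d$-atoms with $|\mathbb E_{X\in C}\prod_ig_i(X_i)|\ge e^{-Kn}$, then all but at most $\varepsilon n$ leading factors satisfy $\|b_{i,0}\|_*\ge\eta$.*

*Proof.* Let $Y_0,\dots,Y_d\in\mathbb F^n$ be uniform subject to $\sum_jY_j\in C$. Put $\Phi(X)=\sum_iP_i(X_i)$ and $B_j=\bigotimes_ib_{i,j}$. The average in the statement equals
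$$\mathbb E_Y\,e_p\Big(\Phi\Big(\sum_jY_j\Big)\Big)\prod_{j=0}^dB_j(Y).$$
The law of $Y$ is unchanged by adding a word of $C$ to any $Y_j$. Add independent uniform words to all $Y_j$, and apply (2) with $Y$ fixed. This gives $\|e_p(\Phi)\|_{U^{d+1}(C)}\ge e^{-Kn}$. Let $W\subseteq C$ be the subcode from Lemma 10.

Now instead add independent uniform $h_1,\dots,h_d\in W$ to $Y_1,\dots,Y_d$. The terms of $\Phi$ of degree above $d$ do not change. Put $b_i^*=b_{i,0}\,e_p(d!\,a_{d,i}y_1\cdots y_d)$. By (★), for fixed $Y$ the integrand is
$$\Big(\bigotimes_ib_i^*\Big)(Y_1+h_1,\dots,Y_d+h_d)$$
times a cylinder product on $W^d$. The tuple $(Y_1,\dots,Y_d)$ is uniform on $(\mathbb F^n)^d$. So (2) and Hölder's inequality give
$$e^{-2^dKn}\le\mathbb E_{h_1,\dots,h_d\in W}\prod_i\rho_{b_i^*}(h_{1,i},\dots,h_{d,i}).$$

At the $o(n)$ coordinates with $v(x_i)=0$ the factors are constants in $[0,1]$, and we drop them. On the other coordinates $W$ is a code of rate at least $R/2$. Proposition 8 gives $[\rho_{b_i^*}]\ge\eta$ for all but $\varepsilon n$ indices. Finally, by (2),
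$$[\rho_{b_i^*}]=\max_a\|b_i^*\,e_p(-ay_1\cdots y_d)\|_\square^{2^d}\le\|b_{i,0}\|_*.\qquad∎$$

### 6.3 The induction

**Step A: $\mathcal A_0$ is good.** Its members are the sums $\sum_Pc_Pe_p(P)$ with $\sum_P|c_P|\le1$, over distinct polynomials of degree at most $s$ with zero constant term.

First consider the subclass with at most $\ell$ terms. A vector function with components in this subclass has the form $g_i=\sum_{P\in\mathcal P_i}c_{i,P}e_p(P)$, where $|\mathcal P_i|\le q\ell$ and $\sum_P\|c_{i,P}\|_1\le q$. By (3), $\|c_{i,P}\|_1\le u(g_i)+o(1)$. Expand the product and apply Lemma 11 with $e^{-K}=\varepsilon/(2q)$. The left side of (1) is at most
$$(\varepsilon/2)^n+e^{o(n)}\prod_i(u(g_i)+o(1)).$$
So this subclass is good.

For general $g\in\mathcal A_0$, let $g'$ consist of the terms with $|c_P|\ge\eta$. There are at most $1/\eta$ of them. We have $|g'|,|g''|\le1$, and by (3),
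$$u(g'')^2\le\mathbb E|g''|^2\le\eta+o(1).$$
Using independence of $\lceil\beta n\rceil$ coordinates in $T$, the average in Lemma 12(b) is at most $(2\eta)^{\beta n/2}$. For small $\eta$, Lemma 12 applies.

**Step B: if $\mathcal A_{d-1}$ is good and $1\le d\le s$, then $\mathcal A_d$ is good.** Write $g\in\mathcal A_d$ as a convex combination of atoms. Split each leading factor as $b_0=b'+b''$ by Lemma 13, with the family $\Psi_d$ and a small $\eta$. This gives $g=g'+g''$ with $|g'|\le2$ and $|g''|\le3$. We check the remaining hypotheses of Lemma 12.

*The function $g'$ lies in $L\mathcal A_{d-1}$.* By (★), an atom with leading factor $e_p(ay_1\cdots y_d)\phi\in\Psi_d$ equals
$$e_p\big(P(x)+ax^d/d!\big)\;\mathbb E\big[\tilde b_1\cdots\tilde b_d\ \big|\ y_0+\dots+y_d=x\big],$$
where $|\tilde b_j|\le1$ and $\tilde b_j$ does not depend on $y_j$. Conditioning on $y_0$ writes this as an average of $(d-1)$-atoms.

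*The quantity $u(g'')$ is small.* The correlation of $g''$ with a phase $e_p(P')$ is a convex combination of terms
$$\mathbb E_y\,e_p\big((P-P')(y_0+\dots+y_d)\big)\,b''b_1\cdots b_d.$$
If $\deg(P-P')>d$, such a term is $o(1)$ by (2) and (3). Otherwise fix $y_0$ and use (★) to bound it by $\|b''\|_*\le\eta$. So $u(g'')\le\eta+o(1)$.

*Condition (b) holds.* Both $g'/3$ and $g''/3$ are convex combinations of $d$-atoms. For $g''/3$, all leading factors have $\|\cdot\|_*\le\eta$. Apply Lemma 14 with $e^{-K}=\gamma/3$ and $\varepsilon=\beta/2$, and take $\eta$ smaller than the constant it provides.

**Step C: the class of all functions bounded by $1$ is good.** By Steps A and B, $\mathcal A_s$ is good. Given $|g|\le1$, apply Lemma 13 to $f(y)=g(y_0+\dots+y_s)$, with the family of cylinder products on $\mathbb F^{s+1}$. Let $g'$ and $g''$ be the conditional expectations of $f'$ and $f''$ given $y_0+\dots+y_s$. Then $g=g'+g''$, $g'\in L\mathcal A_s$, $|g'|\le2$ and $|g''|\le3$.

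The function $g''(y_0+\dots+y_s)$ is an average of translates of $f''$, so its cut norm is at most $\eta$. For $\deg P\le s$, the function $e_p(P(y_0+\dots+y_s))$ is a cylinder product. Together with (2), this gives
$$u(g'')\le\eta,\qquad\|g''/3\|_{U^{s+1}}\le\eta^{1/2^{s+1}}.$$

For (b), choose $B\subseteq T$ of size $\lceil\beta n\rceil$. Since $R>1/(s+1)$, for small $\beta$ we can partition $[n]\setminus B$ into sets $I_0,\dots,I_s$ of size at most $k-|B|$. Choose linear maps $\iota_j:\mathbb F^B\to C[I_j]$ with $\iota_j(y)|_B=y$.

Replace $X$ by $X+\sum_j\iota_j(y_j)$, with independent uniform $y_j\in\mathbb F^B$. For fixed $X$, the factors indexed by $I_j$ do not depend on $y_j$. By (2), the average in (b) is at most
$$3^n\prod_{i\in B}\|g_i''/3\|_{U^{s+1}}\le3^n\eta^{\beta n/2^{s+1}}.$$
This is at most $\gamma^n$ for small $\eta$. Lemma 12 now proves Theorem 3, and with it Theorems 1 and 2. ∎

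## References

* **[AG]** C. Amorino, A. Gloter. *Minimax rate for multivariate data under componentwise local differential privacy constraints.* arXiv, May 2023.
* **[BCPZZ]** J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, K. Z. Zheng. *Algorithmic list decoding of Reed–Solomon codes up to capacity.* arXiv:2609.08005.
* **[BDIR]** F. Benhamouda, A. Degwekar, Y. Ishai, T. Rabin. *On the local leakage resilience of linear secret sharing schemes.* CRYPTO 2018; J. Cryptology, 2021.
* **[HMSY]** Hwang, Maji, Shkredov, Ye. Preprint, 2026. Cited as described in [SW] and [ZWK].
* **[J]** F. G. Jeronimo. *Algorithmic list decoding at capacity and optimal proximity gaps for Reed–Solomon codes.* arXiv:2609.05870.
* **[Ka]** D. Kasser. *An improvement upon the bounds for the local leakage resilience of Shamir's secret sharing scheme.* TCC 2024.
* **[KK]** O. Klein, I. Komargodski. *New bounds on the local leakage resilience of Shamir's secret sharing scheme.* CRYPTO 2023.
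* **[MPSW]** H. K. Maji, A. Paskin-Cherniavsky, T. Suad, M. Wang. *Constructing locally leakage-resilient linear secret-sharing schemes.* CRYPTO 2021.
* **[N1]** H. H. Nguyen. *Towards breaking the half-barrier of local leakage-resilient Shamir's secret sharing.* CRYPTO 2024.
* **[N2]** H. H. Nguyen. *Local leakage resilience of Shamir secret sharing: below half threshold rate.* arXiv:2610.17711.
* **[SW]** Y. Sun, M. Wootters. *Improved local leakage resilience of Shamir secret sharing and worst-case optimal polynomial intersection.* arXiv:2610.12357.
* **[TTV]** L. Trevisan, M. Tulsiani, S. Vadhan. *Regularity, boosting, and efficiently simulating every high-entropy distribution.* CCC 2009.
* **[TV]** T. Tao, V. Vu. *Additive Combinatorics.* Cambridge University Press, 2006.
* **[Z]** Y. Zhao. *An arithmetic transference proof of a relative Szemerédi theorem.* Math. Proc. Cambridge Philos. Soc., 2014.
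* **[ZWK]** C. Zhang, X. Wang, X. Kong. *An explicit below half threshold bound for the local leakage resilience of Shamir's secret sharing scheme.* arXiv:2611.12325.
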